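# Beating the factor 2 for capacitated vehicle routing in general metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(2-\varepsilon)$-approximation algorithm for unit-demand capacitated vehicle routing in arbitrary metrics and with arbitrary capacity, where $\varepsilon>0$ is an absolute constant. The best previous ratio was 2. Classical tour partitioning cannot beat 2 even when it is given an optimal travelling salesman tour. For graphic metrics we also obtain the explicit ratio $106/57<1.86$.

## 1. Introduction

In the unit-demand capacitated vehicle routing problem (CVRP) we are given a metric $c$ on a depot $r$ and $n$ clients, and a capacity $k\le n$. We seek tours through $r$ of minimum total length, opt, that serve all clients, each tour serving at most $k$ of them.

**Previous results.** Tour partitioning [HR85, AG90] applied to a Christofides–Serdyukov tour [Chr76, Ser78] has ratio $5/2$. Blauth, Traub and Vygen [BTV23] improved this to $5/2-1/3000$. In October 2026, Zhao and Xiao [ZX26] obtained ratio 2 by partitioning a tour built with weighted matroid parity (see also the account in [Wan26]).

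The factor 2 is the limit of tour partitioning [LS90]. For unbounded $k$, better ratios were known only in special metrics. Examples are the ratio 1.95 of Mömke and Zhou for graphic metrics [MZ23] and the recent Euclidean approximation scheme [FGMRS26].

**Theorem 1.** There is an absolute constant $\varepsilon>0$ such that unit-demand CVRP in general metrics, with $k$ part of the input, has a deterministic polynomial-time $(2-\varepsilon)$-approximation algorithm.

The proof is a limiting argument. We do not compute $\varepsilon$, and the value it would give is extremely small. For graphic metrics, a short separate argument gives an explicit improvement on 1.95, answering the main question of [MZ23].

**Theorem 2.** Graphic CVRP has a polynomial-time $106/57$-approximation algorithm.

**Outline.** As in [BTV23], we study instances on which the known analysis is nearly tight. Matroid parity produces *loops*, which are pairs of trees that meet at a *peak*. We show that each of the following statements holds, since otherwise some solution is cheaper than $2\,\mathrm{opt}$ by a constant factor.

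1. With suitable rewards for peaks, each loop carries demand about as far from the depot as its peak (Sections 4 and 5).
2. Each of the two trees of a loop fits into one vehicle (Section 6).
3. A partly loaded vehicle is far from the clients of all other loops (Section 7).
4. Essentially all demand of a loop sits at its peak (Section 8).

In the remaining situation, a second matroid parity computation beats 2 (Section 9).

## 2. Tools

Call $h(v)=c(r,v)$ the *height* of $v$. We may assume that all clients have positive height. Give each client demand $1/k$ and each vehicle capacity 1. A *tour* is a closed walk through $r$. Our constructions may split a client's demand between tours. By integrality of bipartite flows, such a solution can be turned into an ordinary one at no cost.

For a portion $D$ of the demand, let $R(D)=\int_D h$. Let $R$ be this value for the entire demand. For a tour $Q$, let $H_Q$ be the largest height of a client it serves. Fix an optimal solution $\mathcal O$, shortcut so that each client is visited once. Then
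$$R\le\sum_{Q\in\mathcal O}H_Q\le \mathrm{opt}/2 .$$

### Cutting tours

Lay out the demand of a tour $W$ on the real line in order of service. Let $y(t)$ be the height of the client at position $t$. Positions beyond either end represent the depot at that end of $W$ and have $y=0$.

*Cutting* at $t$ inserts a round trip to the depot, at cost $2y(t)$. Cutting at all points of a grid $\tau+\ell\mathbb Z$ gives tours of load at most $\ell$. Averaged over $\tau$, this costs $2R(W)/\ell$. Applying this to additional demand only gives the following.

**Slack rule.** A tour of load at most $1-\eta$ can take on any additional demand $D$ at the clients it visits, and then be made feasible at cost $2R(D)/\eta$.

### Trees, loops and systems

Trees may contain several copies of a point. A *rooted* tree has $r$ as its root.

A tree $U$ can be *traversed* from a vertex $a$ to a vertex $b$, using the $a$–$b$ path once and every other edge twice. This walk has length at most $2c(U)-c(a,b)$. We *split* $U$ at a visit of this walk to $v$ by taking the subtree traversed before the visit and the subtree traversed after it. These two trees share only the path from $v$ to the $a$–$b$ path.

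*Doubling* a rooted tree $U$ gives a tour of length $2c(U)$. *Merging* rooted trees $U\ni x$ and $U'\ni x'$ along $xx'$ gives a tour of length at most $2c(U)+2c(U')-\mathrm{sav}(x,x')$. Here
$$\mathrm{sav}(x,x')=h(x)+h(x')-c(x,x')\ge0$$
is the Clarke–Wright saving [CW64].

A *loop* $C$ is a pair of rooted trees $U_1,U_2$ that both contain a client $p$, the *peak*. Write $c(C)=c(U_1)+c(U_2)$. The *height* of $C$ is $H=H_C=h(p)$. The two root–$p$ paths are its *spines*. Merging $U_1$ and $U_2$ at $p$ gives its *standard tour*, of length at most $2c(C)-2H$.

A *system* $\mathcal S$ is a family of loops and of further rooted trees, called *plain*. Each client *belongs* to one member, which contains it and carries its demand. Each peak belongs to its own loop. Let $c(\mathcal S)$ be the total cost of the trees, let $H(\mathcal S)=\sum_C H_C$, and let $R_C$ be the $R$-value of the demand of $C$. Cutting the standard tours and the doubled plain trees gives a solution of cost at most
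$$2\big(c(\mathcal S)-H(\mathcal S)+R\big).\tag{1}$$

### Matroid parity

We use the theorem of Iwata and Kobayashi [IK22] in the following form. Given a multigraph whose edges are partitioned into weighted pairs, a minimum-weight spanning tree that is a union of pairs can be found in deterministic polynomial time.

The use of this theorem for CVRP is due to Zhao and Xiao [ZX26]. We need a version with arbitrary rewards. A *branch* of a tree $T$ rooted at $r$ is a component of $T-r$ together with its edge to $r$.

**Lemma 3.** Let $X$ be a set of points, copies allowed, with rewards $\rho(uv)\ge0$ on pairs. In polynomial time we can minimize $2c(T)-\rho(P)$ over all spanning trees $T$ of $X\cup\{r\}$ and all sets $P$ of pairs whose $2|P|$ ends lie in different branches of $T$.

*Proof.* Take a vertex $z$ and two copies $X',X''$ of $X$. Create the following pairs, each with its own parallel edges.

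- For distinct $u,v\in X$, the pair $\{u'v',u''v''\}$ has weight $2c(u,v)$.
- Any two distinct edges at $z$ form a pair. An edge $zv'$ contributes weight $2h(v)$ and an edge $zv''$ contributes 0. From the weight of $\{zu'',zv''\}$ we subtract $\rho(uv)$.

A spanning tree made of pairs consists of two copies of a forest on $X$, with exactly one edge $zu'$ and one edge $zv''$ per component. The forest and the edges $zu'$ define $T$, and the pairs $\{zu'',zv''\}$ define $P$. The weight is $2c(T)-\rho(P)$.

Conversely, given $(T,P)$, choose one edge $zv''$ per branch, using the ends of $P$ where present. Pair these edges as in $P$. The remaining edges at $z$ are even in number, so pair them arbitrarily. The weight is at most $2c(T)-\rho(P)$. ∎

Let $X$ contain two copies of every client. Given $g\ge0$, give the two copies of $v$ the reward $2g(v)h(v)$ and give all other pairs reward 0. Each selected pair of copies defines a loop, and the other branches are plain.

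Let $\mathcal Q$ be any family of tours that partitions the clients, and choose a client $p_Q$ of each $Q$. Breaking each $Q$ at $p_Q$ into two rooted paths gives a feasible choice in Lemma 3. So the computed system satisfies
$$c(\mathcal S)-\sum_C g(p_C)H_C\le\sum_{Q\in\mathcal Q}\big(c(Q)-g(p_Q)h(p_Q)\big).\tag{2}$$
For $g=1$, (1) and (2) give a solution of cost at most $2(\mathrm{opt}-\sum_{\mathcal O}H_Q+R)$. This is the 2-approximation of [ZX26].

## 3. The algorithm and the standing assumption

For a constant $N$, the algorithm $A_N$ builds a list of candidate solutions and returns the cheapest. Each candidate is introduced below at the point where it is analysed. No construction uses $\mathcal O$, which appears only in the analysis.

The constructions involve three kinds of choices, and $A_N$ searches all of them.

- There is a bounded number of numerical parameters and thresholds. For each, $A_N$ tries all values $a/b$ with integers $1\le a,b\le N$.
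- Random stamps and coins need only 4-wise independence. They come from sample spaces of polynomial size [ABI86].
- The choice of a grid, or of boundedly many cut positions on a tour, splits into polynomially many cases. In each case all costs and loads are linear.

Thus $A_N$ is deterministic and runs in polynomial time. We prove that for some $N$ its ratio is at most $2-1/N$. **Suppose not.** Then for every $N$ there is an instance, scaled so that $\mathrm{opt}=1$, on which
$$\text{every candidate costs more than }2-1/N.\tag{$\star$}$$

**Conventions.** Asymptotics refer to $N\to\infty$, and everything remains valid along subsequences. A parameter varies *slowly* if it is chosen by the usual diagonal argument: errors that are $o(1)$ for each fixed value of the parameter remain $o(1)$.

*Almost all* loops or tours means all except a set of total height $o(1)$, where a tour $Q$ has height $H_Q$. Terms $o(H)$ are uniform over the non-exceptional ones. If nonnegative errors $e_C$ sum to $o(1)$, then $e_C=o(H_C)$ for almost all $C$.

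We use $(\star)$ repeatedly as follows. Suppose a solution has cost bounded by $2+o(1)$, and we can improve the contribution of each loop separately. Then the improvement is $o(H)$ for almost all loops.

When a testable property holds for almost all loops, we *dissolve* the exceptions into plain trees. This changes (1) by $o(1)$.

**The first two candidates.** Cutting a Christofides–Serdyukov tour costs at most $3/2+2R$. This solution and the one from (2) with $g=1$ give
$$R\ge\tfrac14-o(1),\qquad \sum_{Q\in\mathcal O}H_Q\le R+o(1).\tag{3}$$
Hence $\sum_{\mathcal O}(H_Q-R(Q))=o(1)$, and therefore
$$\text{almost all }Q\in\mathcal O\text{ serve demand }1-o(1)\text{ at height }(1-o(1))H_Q.\tag{4}$$

## 4. Tours must carry demand at the height of their peaks

Let $q$ be the power of two with $k\le q<2k$. Give the clients 4-wise independent *stamps* $s_v$, uniform in $\{1,\dots,q\}$. Then $\Pr[s_v\le j]\le j/k$.

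Consider a set of clients of total demand at least $\lambda$, where $\lambda\le1$. For $i\le q$, the number of its stamps that are at most $i$ has mean $\mu\ge\lambda i/2$. By the fourth-moment inequality, this number is zero with probability at most $4/\mu^2$. So the smallest stamp in the set has expectation $O(1/\lambda)$.

For $j\ge1$ let $\lambda_j=4^{-j}/(12j^2)$. For a client $p$, let $I_j(p)$ be the interval of length $\lambda_j$, in the layout of its optimal tour, that starts where the demand of $p$ starts. A client $p$ with $s_p\le j$ is *$j$-bad* if one of the following holds:

1. $I_j(p)$ runs past the end of the layout.
2. Some client in $I_j(p)$ is farther than $h(p)/j$ from $p$.
3. $I_j(p)$ overlaps $I_j(p')$ for another client $p'$ with $s_{p'}\le j$.

Each condition contributes at most $j^2\lambda_j$ to the expected total height of $j$-bad clients:

- Condition 1 concerns at most $\lambda_jk$ clients per tour.
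- In condition 2, $h(p)$ is less than $j$ times the length of the part of the tour inside $I_j(p)$. Each edge lies inside at most $\lambda_jk$ intervals.
- In condition 3 there are at most $2\lambda_jk$ choices of $p'$, and both stamps are at most $j$ with probability at most $(j/k)^2$.

By Markov's inequality and a union bound, with probability at least $3/4$ the $j$-bad clients have total height at most $2^{-j}$ for every $j$. Call such stamps *good*. We fix good stamps for the rest of this section.

A computed family of tours carrying all demand is *tight* if its total length plus $2R$ is at most $2+o(1)$. For a tour $W$ of the family, let
$$f(t)=\sum_{i\in\mathbb Z}y(t+i).$$
This function has period 1 and mean $R(W)$. Cutting along the grid $t+\mathbb Z$ costs $2f(t)$. By $(\star)$,
$$\sum_W\int_0^1(f-\min f)=\sum_W\big(R(W)-\min f\big)=o(1).\tag{5}$$

Let $\omega\to0$ slowly, and call a position $t$ *typical* if $f(t)\le(1+\omega)R(W)$. At all other positions, $f\le(1+1/\omega)(f-\min f)$. So **the demand at atypical positions has total $R$-value $o(1)$.**

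Now suppose that some tours of a tight family have *peaks*, which are distinct clients. A tour with peak $p$ is given height $H=h(p)$. It also has a *pivot*, which is a visit to a point within $o(H)$ of $p$. We put the pivot at position 0.

**Lemma 4.** For every fixed $j\ge8$ there is $\eta=\eta_j\in(0,1/j)$, depending only on $j$, with the following property. Except for total height $O(1/j)+o(1)$, each tour whose peak has stamp at most $j$ is of one of two kinds:

- *flat*: $y(t)\ge(1-4/j)H$ for all $|t|\le\eta$;
- *clustered*: some stretch of the tour has length at most $H/j$, lies within $2H/j$ of $p$, and carries demand at least $\eta$.

*Proof.* Write $\lambda=\lambda_j$. Tours with a $j$-bad peak, and tours longer than $jH$, have total height $O(1/j)$. Disregard them.

Suppose a remaining tour carries at least half of the demand $I_j(p)$. Its visits can be divided into at most $j^2+1$ stretches of length at most $H/j$. So it is clustered, provided $\eta\le\lambda/(2j^2+2)$.

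Let $B$ be the total height of the remaining tours that are not flat and carry less than half of $I_j(p)$. We bound $B$ by constructing a candidate.

*The candidate.* Each non-flat tour with a peak becomes a *donor* with probability $1/2$. Concatenate all other tours into one *host* tour. Cut the host along $\tau+\ell\mathbb Z$, where $\ell$ is uniform in $[1-3\eta,1-2\eta]$ and $\tau$ is uniform in $[0,\ell)$.

A donor has a position $t$ with $|t|\le\eta$ and $y(t)<(1-4/j)H$. Cut the donor along the cheapest grid $t'+\mathbb Z$ with $t'$ within $\eta$ of the pivot, on the side opposite to $t$. By (5), the expected total cost so far is at most $2+O(\eta)+o(1)$.

Suppose the host has a cut at a client $v$ with $c(v,p)\le H/j$, where $p$ is the peak of a donor. Cut this donor also at $t$. Its piece between $t'$ and $t$ then consists of two depot-to-pivot walks, each of load at most $\eta$. Extend both walks to $v$, and use them in place of the two edges $vr$ of the host cut. The cost changes by at most
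$$2y(t)+2c(v,p)+o(H)-2h(v)\le-2H/j .$$
Apply this operation along a maximum-saving matching between donors and host cuts. Each piece of the host receives load at most $2\eta$, so the result is feasible.

*The probability of a suitable cut.* Let $I$ be a set of host positions of measure $|I|\le1$, and let $Z$ count the grid points in $I$. Then $\mathbb EZ\ge|I|$ and
$$\mathbb EZ^2\le2\int_I\mathbb E\,\#\{i\in\mathbb Z:x+i\ell\in I\}\,dx .$$
Put $J=\eta^{-1/2}$. The indices $|i|\le J$ contribute at most $2J+1$ to the integrand.

For $i>J$, the variable $x+i\ell$ has density $1/(i\eta)$ on its range. If $i_0>J$ is the least index whose range contains a given point, then at most $1+2\eta i_0$ such ranges contain it. So these densities sum to at most $1/(J\eta)+2=J+2$. The indices $i<-J$ are symmetric.

The integrand is therefore at most $4J+5\le7J$, and
$$\Pr[Z>0]\ge(\mathbb EZ)^2/\mathbb EZ^2\ge|I|\sqrt\eta/14 .$$

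Apply this to the part of $I_j(p)$ that lies on the host. Each tour counted in $B$ is a donor with a host cut inside $I_j(p)$ with probability at least $\lambda\sqrt\eta/112$. These intervals are disjoint, so the corresponding cuts are distinct. Hence the expected saving is $\Omega(B\lambda\sqrt\eta/j)$.

By $(\star)$, $B\le O(j\sqrt\eta/\lambda)+o(1)$. This is at most $1/j+o(1)$ when $\eta$ is small enough. ∎

A flat or clustered tour carries demand at least $\eta_j$ at heights at least $(1-4/j)H$. For almost all such tours, some of this demand is at a typical position, and so $R(W)\ge(1-4/j-o(1))H$. Since $j$ is arbitrary, for every fixed $\Lambda$ we get
$$\sum_{W:\ s_p\le\Lambda}\big(H-R(W)\big)^+=o(1).\tag{6}$$

## 5. Choosing the peaks

Call a family $\mathcal Q$ of tours that partitions the clients *admissible* if both of the following hold:

- $\sum_{\mathcal Q}(c(Q)-H_Q)\le1-R+o(1)$.
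- For some constant $\lambda>0$, almost all $Q\in\mathcal Q$ serve demand at least $\lambda$ at height $(1-o(1))H_Q$.

By (4), $\mathcal O$ is admissible.

**Lemma 5.** Every admissible family satisfies $\sum_{\mathcal Q}H_Q\le R+o(1)$. Moreover, for some good stamps the algorithm finds a system $\mathcal S$ with the following properties.

(a) $c(\mathcal S)\le1+o(1)$, $H(\mathcal S)=R+o(1)$ and $\sum_C|R_C-H_C|=o(1)$. The demand on plain trees has $R$-value $o(1)$.

(b) For every fixed $j$, the loops whose peaks have stamps above $j$ have total height $O(1/j)+o(1)$.

*Proof.* Let $M=\sum_{\mathcal Q}H_Q$. Since $c(Q)\ge2H_Q$, we have $M\le1+o(1)$. In each non-exceptional $Q$, let $p_Q$ have the smallest stamp among the clients at height $(1-o(1))H_Q$. In the other tours choose $p_Q$ arbitrarily.

By Markov's inequality, there are a constant $K=K(\lambda)$ and good stamps for which $\sum H_Qs_{p_Q}\le K$, summed over the non-exceptional tours.

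Fix $\Lambda$, and put $\phi(s)=\Lambda-\min(s,2\Lambda)$. Apply (2) with $g(v)=1+\xi\phi(s_v)$, where $0<\xi\le1/(2\Lambda)$. Write $s_C$ for the stamp of the peak of $C$. We obtain
$$c(\mathcal S)-H(\mathcal S)-\xi\sum_CH_C\phi(s_C)\le1-R-\xi(\Lambda M-K)+o(1),\tag{7}$$
uniformly in $\xi$. Since $H(\mathcal S)\le c(\mathcal S)/2$, it follows that $H(\mathcal S)=O(1)$.

Let $\xi\to0$ slowly. Then (7) gives $c(\mathcal S)-H(\mathcal S)\le1-R+o(1)$. So the standard tours and the doubled plain trees form a tight family.

On the other hand, (1) and $(\star)$ give $c(\mathcal S)-H(\mathcal S)\ge1-R-1/N$. Substituting this in (7) and dividing by $\xi$ yields
$$\sum_CH_C\phi(s_C)\ge\Lambda M-K-o(1).$$
Now $\phi(s)\le\Lambda\cdot\mathbf 1[s\le2\Lambda]-\min(s,\Lambda)$. By (6), the loops with $s_C\le2\Lambda$ have total height at most $R+o(1)$. Therefore
$$\sum_CH_C\min(s_C,\Lambda)\le K+\Lambda(R-M)+o(1),\qquad H(\mathcal S)\ge M-K/\Lambda-o(1).$$
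The first inequality gives $M\le R+K/\Lambda+o(1)$. As $\Lambda$ is arbitrary, the first claim follows.

Now take $\mathcal Q=\mathcal O$, so that $M\ge R$, and let $\Lambda\to\infty$ slowly. The two inequalities give (b) and $H(\mathcal S)\ge R-o(1)$. By (b) and (6), $\sum_C(H_C-R_C)^+=o(1)$. Together with $\sum_CR_C\le R$ and $c(\mathcal S)-H(\mathcal S)\le1-R+o(1)$, this gives (a). ∎

The first claim of Lemma 5 restricts the optimal tours.

**Lemma 6.** For every $\lambda>0$ there is $\kappa>0$ such that the following holds for all large $N$, except for optimal tours of total height at most $\lambda$. If an edge $xx'$ of $Q\in\mathcal O$ has demand at least $\lambda$ on each side of it in $Q$, then
$$c(x,x')\le\min(h(x),h(x'))-\kappa H_Q .$$

*Proof.* Otherwise, along a subsequence, tours of total height at least $\lambda$ have such an edge with $c(x,x')\ge\min(h(x),h(x'))-o(H_Q)$. In each of them, replace this edge by $xr$ and $rx'$. This adds length at most $(1+o(1))H_Q$.

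By (4), for almost all of these $Q$, both new tours serve demand at least $\lambda/2$ at height $(1-o(1))H_Q$. The resulting family is admissible and has total height at least $R+\lambda-o(1)$. This contradicts Lemma 5. ∎

From now on, fix the stamps and the system of Lemma 5. After dissolving exceptions, every loop has $R_C=H+o(H)$. By Lemmas 4 and 5(b), for every fixed $j\ge8$, all loops except total height $O(1/j)+o(1)$ satisfy
$$C\text{ carries demand at least }\eta_j\text{ at heights at least }(1-4/j)H.\tag{8}$$

## 6. Two vehicles per loop

**Lemma 7.** After dissolving loops of total height $o(1)$, we can rebuild the two trees of each loop, keeping its clients and its peak, at total extra cost $o(1)$. We can also choose $\zeta=o(1)$ and designate some of the loops' demand as *light*, so that:

- the light demand has total $R$-value $o(\zeta)$;
- each loop tree carries at most $1-\zeta$ demand that is not light;
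- only clients within $o(H)$ of the peak have demand on both trees.

*Proof. Stage 1: finding a good pivot.* Fix $j$, put $\eta=\eta_j$, and apply Lemma 4 to the standard tours. For each flat or clustered loop we define a tour $W$, a position $t^*$ and two trees.

For a flat loop, keep the trees, the standard tour and its pivot. Let $t^*$ minimize $f$ on $[-\eta,\eta]$.

For a clustered loop, we may assume by symmetry that at least half of the demand of the stretch is on $U_1$. Call this demand $D$, and let $v_0$ be a vertex carrying some of it. All of $D$ is within tree distance $H/j$ of $v_0$.

Let $a$ be the last common vertex of the paths from the root to $v_0$ and to $p$. Separate $U_1$ at $a$ into a rooted tree $A\ni v_0$ and a tree $B$ containing $a$ and $p$. The tour $W$ does the following:

1. It traverses $A$ from $r$ to $v_0$.
2. It returns to $a$ along the tree.
3. It traverses $B$ from $a$ to $p$.
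4. It traverses $U_2$ from $p$ to $r$.

This tour has the same length as the standard tour. Let $t^*$ minimize $f$ over the positions of $D$ in $W$. Make it the pivot and shift coordinates so that $t^*=0$.

Split $A$ at the pivot and join each part to $p$ by an edge from the pivot. The first part is the new $U_1$. The second part, $B$ and the old $U_2$, glued at $p$, form the new $U_2$. The extra cost is $O(H/j)$.

In both cases, $U_1$ carries the negative positions of $W$ and $U_2$ carries the positive ones. The tours still form a tight family, so $t^*$ is typical for almost all of these loops. Also $y(t^*)\ge(1-4/j)H$. Hence
$$f(t^*)-y(t^*)\le4H/j+o(H).$$

Let $D_{\rm out}$ be the demand outside $[t^*-1,t^*+1]$. Cut $W$ at $t^*+i$ for all $i\ne0$, and then cut the central piece along its best unit grid. This costs at most
$$2\big(f(t^*)-y(t^*)\big)+2R_C-2R(D_{\rm out}).$$
Comparing with $2R_C$ and using $(\star)$, almost all of these loops have $R(D_{\rm out})\le4H/j+o(H)$. Since $|t^*|\le\eta<1/j$, (5) shows that the demand outside $[-1,1]$ also has $R$-value $O(H/j)+o(H)$.

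Let $j\to\infty$ slowly and dissolve the exceptions. Now each pivot is within $o(H)$ of its peak, and the demand outside $[-1,1]$ has $R$-value $o(H)$. Declare this demand light.

*Stage 2: creating slack.* Fix $j$ anew, put $\eta=\eta_j$, and apply Lemma 4 to the tours $W$ and their pivots. Let $G$ be an interval of length at most $\eta$ on which $y\ge(1-4/j)H$. By (5), the demand at positions $G\pm1$ has $R$-value at most
$$\int_G(f-y)\le4\eta H/j+o(H)$$
for almost all loops.

If $W$ is flat, declare the demand in $[-1,-1+\eta]$ and $[1-\eta,1]$ light.

If $W$ is clustered, all but $o(1)$ of the demand of its stretch lies in $[-1,1]$. By symmetry, assume that the stretch contains an interval $G\subseteq[0,1]$ of length $\eta/3$. Declare the demand at $G-1$ light. Attach a copy of the stretch to $U_1$ at $p$, at cost $O(H/j)$, and move half of $G$ to this copy.

In both cases, each tree now carries at most $1-\eta/6$ demand that is not light. The light demand has total $R$-value $O(\eta/j)+o(1)$. Put $\zeta=\eta/6$, let $j\to\infty$ slowly, and dissolve the exceptions. ∎

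By the slack rule, the light demand can be added at cost $o(1)$ to any solution that visits all clients and has loads at most $1-\zeta$. So from now on, **load** counts only demand that is not light, measured in units of $1-\zeta$. Every solution we construct that visits all clients and has loads at most 1 costs at least $2-o(1)$.

Each loop tree has load at most 1. After dissolving exceptions, the light demand of each loop has $R$-value $o(H)$, so we still have $R_C=H+o(H)$ in the new units.

The *reference solution* doubles every tree and cuts the plain ones. It costs at most $2+o(1)$, and a loop $C$ contributes $2c(C)$. Savings below are measured against it.

For a vertex $x$ of a loop tree, define:

- $d(x)$, its tree distance from the root;
- $a(x)$, the last spine vertex on the path from the root to $x$;
- $\mathrm{dep}(x)=d(x)-d(a(x))$.

Lay out the load along the standard tour of the rebuilt loop, with the merge point at position 0. The load lies in $[-1,1]$. For $\tau\in(0,1)$, let $v_1$ and $v_2$ be the vertices at positions $-\tau$ and $1-\tau$. Splitting $U_i$ at $v_i$ gives a rooted *lower tree* $U_i^-$ and an *upper tree* $U_i^+$ containing $v_i$ and $p$. The trees $U_1^-,U_1^+,U_2^+,U_2^-$ have loads at most $1-\tau,\tau,1-\tau,\tau$, respectively.

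**Lemma 8.** Almost all loops have the following properties.

(a) Every vertex satisfies $d(x)\le h(x)+o(H)$.

(b) All $\tau$ outside a set of measure $o(1)$ are *regular*. This means that $\mathrm{dep}(v_1)$ and $\mathrm{dep}(v_2)$ are $o(H)$, and that $h(v_1)+h(v_2)=H+o(H)$.

(c) For regular $\tau$, we have $c(U_i^-)+c(U_i^+)=c(U_i)+o(H)$. The loop can be served at cost at most $2c(C)+o(H)$ by the two doubled lower trees and one further tour.

(d) For regular $\tau$, every $x\in U_i^+$ satisfies $c(x,v_i)\le h(x)-h(v_i)+o(H)$.

*Proof.* (a) Traversing a tree from $r$ to $x$ and returning directly saves $d(x)-h(x)$.

(b) Cut the standard tour at its last visit to $a(v_1)$ in $U_1$ and at its first visit to $a(v_2)$ in $U_2$. The three resulting tours are feasible. They cost at most $2c(C)-2H+2h(a(v_1))+2h(a(v_2))$.

By (a), $h(a(v))\le h(v)-\mathrm{dep}(v)+o(H)$. So $(\star)$ implies, for almost all loops and all $\tau$,
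$$h(v_1)+h(v_2)-\mathrm{dep}(v_1)-\mathrm{dep}(v_2)\ge H-o(H).$$
The average of $h(v_1)+h(v_2)$ over $\tau$ is $R_C=H+o(H)$. Now (b) follows from Markov's inequality.

(c) Splitting duplicates a path of length $\mathrm{dep}(v_i)$. The further tour goes to $v_1$, traverses $U_1^+$ to $p$, traverses $U_2^+$ to $v_2$, and returns. Its load is at most 1. Its length is at most $2c(U_1^+)+2c(U_2^+)+2(h(v_1)+h(v_2)-H)$.

(d) The vertex $x$ is a descendant of $a(v_i)$. So $c(x,v_i)\le d(x)-d(v_i)+2\,\mathrm{dep}(v_i)$, and (a) applies. ∎

We dissolve the exceptions to Lemma 8.

## 7. Merging partly loaded vehicles

A rooted tree $Z$ carrying part of the load of a loop $C$ is *free* if both of the following hold:

- Its load is at most $1/4$, apart from a portion of $R$-value $o(H)$.
- The remaining clients and load of $C$ can be served by feasible tours of total cost at most $2c(C)-2c(Z)+o(H)$.

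**Lemma 9.** Suppose the algorithm can list polynomially many free trees for each loop, together with the accompanying tours. Then for almost all loops $C$, every listed $Z$, every $x\in Z$, and every client $x'$ not belonging to $C$,
$$c(x,x')\ge h(x)-o\big(H+h(x)\big).$$

*Proof.* Fix $\kappa\in(0,1)$. A *witness* for $C$ is a triple $(Z,x,x')$ as above with
$$g:=h(x)-c(x,x')\ge\kappa\big(H+h(x)\big).$$
Its *weight* is $H+h(x)$. Its *target* is a tree containing $x'$, in the member of the system to which $x'$ belongs. Choose one witness for each loop that has one. It suffices to show that their total weight is $o(1)$.

Make each loop a *source* with probability $1/2$. Keep a witness if its own loop is a source and its target is not part of a source. For each non-source loop, keep only the witnesses pointing to whichever of its two trees receives more weight. For some outcome, at least $1/8$ of the total weight is kept. The targets can now be treated independently.

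Consider a target $U$ whose kept witnesses have total weight $w$ and largest weight $w_{\max}$. We will save $\kappa^2w/16$, up to errors $o(H)$ for each loop involved.

For the moment, ignore the load of plain trees and the exceptional portions in the free trees. Every new tour that meets such load will have remaining load at most $11/12$. So the slack rule restores the ignored load at total cost $o(1)$.

*Case 1: $w_{\max}\ge\kappa w/16$.* Use only the heaviest witness. It suffices to save $g$. If $U$ is plain, merge $Z$ and $U$ along $xx'$.

Otherwise $U$ is a tree of a loop $C'$. Choose a regular $\tau\in(1/3,2/3)$ for $C'$. It splits $U$ at a vertex $v$ into $U^-$ and $U^+$, both of load at most $2/3$. If $x'\in U^-$, use Lemma 8(c) and merge $Z$ with $U^-$ along $xx'$. This saves at least $g$.

If $x'\in U^+$, there are two options.

- Traverse $Z$ to $x$, go to $x'$, traverse $U^+$ to $v$, and return to the depot. Double $U^-$ and the other tree of $C'$. This saves at least $g+c(x',v)-h(v)$.
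- Use Lemma 8(c) and merge $Z$ with $U^-$ along $xv$. This saves $\mathrm{sav}(x,v)\ge g-c(x',v)+h(v)$.

The two bounds average to $g$, so one of the options saves $g$.

*Case 2: $w_{\max}<\kappa w/16$.* Take the multiset of vertices $x'$ of all witnesses pointing to $U$, and add the root if its size is odd. An even multiset of vertices of a tree can be paired by edge-disjoint paths. Pair this multiset in that way.

For paired witnesses $(Z,x,x')$ and $(\tilde Z,\tilde x,\tilde x')$, form the following tour. Traverse $Z$ to $x$, go to $x'$, follow the path to $\tilde x'$, go to $\tilde x$, and traverse $\tilde Z$ to the depot. For a witness paired with the root, the tour simply follows the path to the root.

The other edges of $U$ form subtrees, each touching one of the paths. Double them and attach them to the corresponding tours. No edge of $U$ is used more than twice, so the saving is at least $\sum g\ge\kappa w$.

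If $U$ is a loop tree, at most two of the new tours receive more than $1/3$ of a unit of load from it. Cut those tours at $x$ and $\tilde x$. This makes them feasible and costs at most $8w_{\max}<\kappa w/2$. All other new tours have load at most $5/6$.

Summing over the targets, $(\star)$ shows that the kept weight is $o(1)$. ∎

## 8. The demand sits at the peaks

**Lemma 10.** In almost all loops, load $1-o(1)$ lies within distance $o(H)$ of the peak.

*Proof.* Give each loop tree the height of its loop. We claim that, for every fixed $\gamma>0$, almost all loop trees have load $o(1)$ at heights in $[\gamma H,3H/5]$.

The claim implies the lemma. For regular $\tau$, the lower of $v_1,v_2$ has height at most $H/2+o(H)$. By the claim, with $\gamma\to0$ slowly, it has height $o(H)$ for all $\tau$ outside a set of measure $o(1)$. The other vertex then has height $H+o(H)$. By Lemma 8(d), it lies within $o(H)$ of $p$.

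*Selecting trees.* Suppose the claim fails. Consider the numbers $m'$ for which, for some fixed $\gamma$, the trees with load at least $m'$ at heights in $[\gamma H,3H/5]$ have total height not tending to 0. Let $m\in(0,1]$ be their supremum.

Fix $\gamma\in(0,2/5)$, $\sigma>0$ and a subsequence such that the trees with load at least $0.95m$ in this range have total height at least $\sigma$. Call these trees *selected*.

Let $\theta\to0$ slowly. By the definition of $m$, almost all trees have load at most $1.05m$ at heights in $[\theta H,3H/5]$. So almost all selected trees have load at most $0.1$ at heights in $[\theta H,\gamma H)$.

Choose $j>4/\gamma$ so large that the trees of loops violating (8) have total height at most $\sigma/4$. Put $\lambda=\min(\eta_j/10,\ \sigma\gamma m/100)$, and take $\kappa$ from Lemma 6.

*Choosing a client.* Let an optimal tour $Q$ have its demand laid out on $[0,L]$. Its *middle* consists of the clients whose demand meets $[\lambda,L-\lambda]$. Call a client *inner* if all of the following hold:

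- It lies in the middle of its optimal tour $Q$.
- It has height $(1-o(1))H_Q$.
- $Q$ is not an exception to (4) or to Lemma 6.

The demand of clients that are not inner has $R$-value at most $2\lambda+o(1)$.

Consider a selected tree, say $U_1$. Let $D$ be the first $0.1m$ of its load at heights at least $\gamma H$, in the order of the traversal from the root. Then $R(D)\ge(0.1-o(1))m\gamma H$. So the selected trees for which $D$ contains no inner client at a regular position have total height at most $20\lambda/(m\gamma)+o(1)\le\sigma/5+o(1)$.

After all these exclusions, selected trees of total height at least $\sigma/2$ remain. In each, fix a regular $\tau$ such that position $-\tau$ is in $D$ and $v_1$ is inner. Put $y=h(v_1)$.

The tree $U_1^+$ still carries load at height at most $3H/5$. So Lemma 8(d) gives
$$\gamma H\le y\le3H/5+o(H).$$
The tree $U_1^-$ has load at most $0.2$ at heights at least $\theta H$. By Lemma 8(c), it is free.

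*The optimal tour leaves the tree.* Let $Q$ be the optimal tour of $v_1$, so that $H_Q=y+o(H)$. Suppose that $U_1$ carried the whole middle of $Q$. Then it would have load at least $1-2\lambda-o(1)$ at height $y+o(H)$.

At the corresponding regular values of $\tau$, the two cut vertices have heights $y+o(H)$ and $H-y+o(H)$. Both are below $(1-4/j)H$. So the loop would have load at most $4\lambda+o(1)$ at heights at least $(1-4/j)H$. Its light demand at these heights is $o(1)$, so this contradicts (8).

Hence the middle of $Q$ has an edge $xx'$, where $x$ is carried by $U_1$ and $x'$ is carried by another tree. By Lemma 6,
$$h(x)-c(x,x')\ge\kappa\gamma H-o(H),\qquad h(x),h(x')\le y+o(H).\tag{9}$$
If $x\in U_1^+$, then $c(x,v_1)=o(H)$ by Lemma 8(d), and we replace $x$ by $v_1$. So we may assume that (9) holds with $x\in U_1^-$.

*The contradiction.* Apply Lemma 9 to the list of all free lower trees. The selected trees for which $x'$ does not belong to the same loop have total height $o(1)$.

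In the other cases $x'\in U_2$. The two lower trees have combined load at most 1, so they can be merged in the solution of Lemma 8(c). If $x'\in U_2^-$, merging along $xx'$ saves at least $\kappa\gamma H-o(H)$. If $x'\in U_2^+$, merge along $xv_2$. By Lemma 8(b), Lemma 8(d) and (9),
$$\mathrm{sav}(x,v_2)\ge h(x)-c(x,x')+2h(v_2)-h(x')-o(H)\ge\kappa\gamma H+2H-3y-o(H).$$
This is again at least $\kappa\gamma H-o(H)$.

Thus we save a fixed fraction of $H$ on loops of total height at least $\sigma/4-o(1)$. This contradicts $(\star)$. ∎

## 9. Proof of Theorem 1

Dissolve the exceptions to Lemma 10. Let $\omega\to0$ slowly. The *hub* of a loop is the set of its clients within $\omega H$ of the peak. Since $R_C=H+o(H)$, each hub has demand $1\pm o(1)$. All demand outside the hubs has total $R$-value $o(1)$.

### Step 1: the loops are isolated

Split the standard tour at nine regular hub positions that divide the load of the hub into ten parts of $1/10\pm o(1)$ each. Join each resulting tree to $p$ by an edge of length $o(H)$. This gives trees $Z_1,\dots,Z_{10}$ of total cost $c(C)+o(H)$, where $Z_1$ and $Z_{10}$ are rooted.

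The tree $Z_{10}$ is free, and so is each $Z_1\cup Z_i$ with $i\le9$. Indeed, the remaining pieces form a rooted tree with hub load at most $0.9+o(1)$, and the slack rule handles its other load at cost $o(H)$.

These free trees cover $C$. By Lemma 9, after dissolving exceptions,
$$c(x,x')\ge(1-o(1))h(x)-o(H_C)\tag{10}$$
whenever the client $x$ belongs to a loop $C$ and the client $x'$ does not. In particular, distinct peaks satisfy $c(p,p')\ge(1-o(1))\max(H,H')$.

### Step 2: at least two optimal tours enter each loop

Let $z_i$ be the first vertex on the spine of $U_i$ with $d(z_i)\ge H/4$. Call a client of $C$ *upper* if it occurs in the subtree rooted at $z_1$ or at $z_2$.

Suppose $C$ has at most $k$ upper clients. Detach these two subtrees together with their parent edges. Connect each to the depot by a copy of the preceding part of its spine, which is shorter than $H/4$. Merge them at $p$. The resulting tour serves all upper clients completely, light demand included. Double the two remaining trees. The cost is at most $2c(C)+H-2H$, a saving of $H$.

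So, by $(\star)$, almost all loops have more than $k$ upper clients.

Next, give each pair consisting of a hub and an optimal tour a value equal to their common demand, divided by the larger of 1 and the demand of the hub. This is a fractional bipartite matching that covers every hub to extent $1-o(1)$. By integrality, almost all loops $C$ can be assigned distinct optimal tours $Q_C$, with $Q_C$ serving a client $v_C$ of the hub of $C$.

Call $C$ *active* if it has such a tour and has more than $k$ upper clients. Almost all loops are active. An active loop has an upper client $u_C$ that is not on $Q_C$. By Lemma 8(a), we have $c(u_C,p)\le h(u_C)+H-H/2+o(H)$. That is,
$$\mathrm{sav}(u_C,p)\ge H/2-o(H).\tag{11}$$

### Step 3: a second matroid parity computation

Let $X$ consist of all clients and three further copies $p^1,p^2,p^3$ of each peak $p$. Set
$$\rho(p^1p^2)=4H,\qquad\rho(p^3u)=2H+\mathrm{sav}(p,u)\quad\text{for every client }u.$$
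All other rewards are 0. Compute $(T,P)$ by Lemma 3, and discard the pairs of reward 0.

Merge the two branches of each pair and double all other branches. For each peak, add a round trip to $p$ if $p^1p^2\notin P$, and another if $p^3$ is unpaired. Each reward equals the saving of the merge plus the cost $2H$ of the round trip it replaces. So the resulting tours visit all clients and have total length
$$L\le2c(T)-\rho(P)+4\sum_CH_C .$$
Moreover, each hub has two *designated* tours through its peak, and no tour is designated twice.

To bound $L$, we build a feasible choice $(T^*,P^*)$ from $\mathcal O$.

For each active $C$, break $Q_C$ at $v_C$ into two rooted paths, ending at $p^1$ and $p^2$. This costs $o(H)$. Turn every other optimal tour into a rooted path by deleting its last edge. Regard $p^1,p^2$ as belonging to $C$. *Mark* $p^1$, $p^2$ and $u_C$ for each active $C$.

For each marked vertex, take the maximal subpath that ends at it and consists of vertices of its loop. Let $x$ be the first vertex of this subpath, and let $x'$ be the predecessor of $x$. Replace the edge $x'x$ by $rx$. If $x'=r$, nothing changes. Otherwise, by (10), the cost increases by at most $o(c(x,x')+H_C)$.

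Two marked vertices on the same path belong to different loops, because $u_C$ is not on $Q_C$. So the replaced edges are distinct, and the total increase is $o(1)$. For the same reason, all marked vertices end up in different branches.

For each active loop, attach $p^3$ directly to $r$, and put $p^1p^2$ and $p^3u_C$ into $P^*$. For inactive loops, attach the three copies to their peak at no cost. Then
$$c(T^*)\le1+o(1)+\sum_{\text{active}}H_C,\qquad \rho(P^*)=\sum_{\text{active}}\big(6H_C+\mathrm{sav}(u_C,p_C)\big).$$
The active loops have total height $R+o(1)$, and the inactive ones have total height $o(1)$. By the optimality of $(T,P)$, together with (11) and (3),
$$L\le2-\sum_{\text{active}}\mathrm{sav}(u_C,p_C)+o(1)\le2-\frac R2+o(1)\le\frac{15}8+o(1).$$

### Step 4: restoring feasibility

On these tours, choose one visit to each hub client, and also the designated visits to the peaks. Along each tour, group the chosen visits into maximal *runs* belonging to the same hub.

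By Step 1, a run of the hub of $C$ is preceded by a walk of length at least $H_C/2$, starting from the previous run or from the depot. These walks are disjoint. So the sum of $H_C$ over all runs is $O(1)$.

Consider a run that goes from $a$ to $b$ in the hub with peak $p$. Replace this part of the tour by $a,p,b$. Close the removed part into a closed walk through $p$. This costs at most $4\omega H_C$ per run, and hence $o(1)$ in total.

For each hub, concatenate its closed walks. Divide the result into two closed walks through $p$, each serving half of the hub, at cost at most $2\omega H_C$. Insert one into each designated tour.

All clients are still visited, and each tour serves hub demand at most $1/2+o(1)$. The demand outside the hubs has $R$-value $o(1)$, so the slack rule serves it at cost $o(1)$.

This candidate is feasible and costs at most $15/8+o(1)$, contradicting $(\star)$. Hence some $A_N$ has ratio at most $2-1/N$. ∎

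## 10. Proof of Theorem 2

Here $c$ is the shortest-path metric of a connected unweighted graph, and all $n$ vertices other than $r$ are clients. We refine the counting argument of [MZ23] and combine it with the tour of [ZX26].

Let an optimal tour $Q$ serve $q\ge1$ clients, and put $e=c(Q)-2H_Q$. As a closed walk in the graph, $Q$ passes every height $1,\dots,H_Q-1$ at least twice. So at most $e+2i+1$ of its clients have height at least $H_Q-i$. With $x=(q-e)^+$, this gives
$$\sum_{v\in Q}(H_Q-h(v))\ge\sum_{i\ge0}(x-2i-1)^+\ge\frac{x^2-1}4 .$$
For $a\in[0,1]$ we have $x^2/(2q)\ge a(q-e)-a^2q/2$. Since $q\le k$,
$$\frac{2\sum_{v\in Q}h(v)-\frac12}{k}\le2H_Q-\frac{x^2}{2q}\le c(Q)-(1-a)e-\Big(a-\frac{a^2}2\Big)q .$$
There are at most $\mathrm{opt}/2$ tours. Summing, with $E$ the sum of the values $e$,
$$2R\le\mathrm{opt}-(1-a)E-\Big(a-\frac{a^2}2\Big)n+\frac{\mathrm{opt}}{4k}.$$

We can compute travelling salesman tours with each of the following length bounds:

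- $\mathrm{opt}+E$, by (2) with $g=1$;
- $n+\mathrm{opt}/2$, by the Christofides–Serdyukov algorithm;
- $\alpha\cdot\mathrm{opt}$, by any $\alpha$-approximation for graphic TSP.

Let $B\ge\mathrm{opt}/2$ be the convex combination of these bounds with weights $1-a$, $a-a^2/2$ and $a^2/2$. By [AG90], partitioning the shortest of the three tours costs at most
$$\Big(1-\frac1k\Big)B+2R\le\Big(2-\frac a2+\frac{(2\alpha-1)a^2}4\Big)\mathrm{opt}.$$
Taking $a=1/(2\alpha-1)$ gives the ratio $2-1/(8\alpha-4)$. Gupta, Sohrabi and Tunçel [GST26] achieve $\alpha=89/64$, which gives $106/57$. ∎
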